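\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\O{{\mathcal{O}}}
\def\X{{\mathcal{X}}}
\def\Y{{\mathcal{Y}}}
\def\E{{\mathcal{E}}}
\def\G{{\mathcal{G}}}
\def\M{{\overline{M}}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Wahl divisors]{Wahl divisors in KSBA moduli spaces, and degenerations of surfaces with $p_g=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every component of the KSBA compactification of the moduli space of surfaces of general type, the locus where $mK$ is not Cartier is empty or of pure codimension one. It is a union of divisors indexed by Wahl singularities, whose numerical classes are tautological. No vanishing of obstructions is assumed. For $p_g=0$ we prove a converse to the Lee--Park construction: every non-rigid surface, and so every surface with $K^2\leq 4$, degenerates to a non-Gorenstein KSBA surface. On a component of dimension at least two, all normal non-Gorenstein surfaces are connected to each other through non-Gorenstein boundary divisors.
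\end{abstract}

\maketitle

\section{Introduction} \label{s1}

The \textit{index} of a Koll\'ar--Shepherd-Barron--Alexeev (KSBA) surface $X$ is the least $m\geq 1$ such that $mK_X$ is Cartier. Thus $X$ is Gorenstein exactly when its index is $1$. Fix $K^2$, $p_g$ and $q$. Let $M$ be the moduli space of canonical models of surfaces of general type with these invariants, and let $\M$ be its closure in the projective moduli space of KSBA surfaces \cite{KSB88,Kol23}.

The best understood non-Gorenstein members of $\M$ have a single singularity with a rational homology disk smoothing. It is either a \textit{Wahl singularity} $\frac{1}{n^2}(1,na-1)$, or one of three elliptic quotient singularities. In the absence of local-to-global obstructions, such a surface lies on a boundary divisor \cite{H12}. For $p_g=0$ these surfaces come from the method of Lee and Park \cite{LP07,PPS09a,PPS09b}, and Stern and Urz\'ua \cite{SU16} list more than a hundred of them. In a few obstructed cases, boundary divisors have been found by explicit classification \cite{R17,FPRR22}.

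These works begin with a singular surface, and they describe $\M$ near it. They do not say whether a given component of $\M$ has any such divisor, whether the divisors account for all the indices on it, or whether they are connected to each other. The size of the indices and the connection of the known examples are both raised at the end of \cite{SU16}. In this paper we treat these questions on arbitrary components. The first theorem holds for all invariants.

\begin{theorem} \label{A}
Let $T\subset \M$ be an irreducible closed subvariety which meets $M$, for example an irreducible component. For every $m\geq 1$, the set of $[X]\in T$ such that $mK_X$ is not Cartier is empty or of pure codimension one in $T$. The index of any $[X]\in T$ is the least common multiple of the indices of the general members of the prime divisors of $T$ through $[X]$.
\end{theorem}

The boundary as a whole need not have pure codimension one; see \cite{FPR17}. The second theorem shows that for $p_g=0$ the divisors of Theorem \ref{A} are always present.

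\begin{theorem} \label{B}
Assume $p_g=0$. Let $T$ be as in Theorem \ref{A} with $\dim T\geq 1$, and let $Z\subset T$ be the set of non-Gorenstein surfaces.
\begin{enumerate}
\item The set $Z$ is a nonempty divisor. It meets every irreducible complete curve in $T$ which has a normal member.
\item If $\dim T\geq 2$, then all the normal members of $Z$ belong to one connected component of $Z$.
\item Either $T$ has a member which is not log terminal, or it has a member with a crepant partial resolution containing at least $\dim T$ Wahl singularities.
\end{enumerate}
\end{theorem}

For $p_g=0$, each component of $M$ has dimension at least $10-2K^2$. Hence all of Theorem \ref{B} applies to every component with $K^2\leq 4$, whatever the fundamental group. In particular, each canonical surface with $p_g=0$ and $K^2\leq 4$ is a fiber of a $\Q$-Gorenstein family, over an irreducible curve, which also has a non-Gorenstein fiber. We do not prove that this fiber can be chosen normal or rational.

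Both theorems come from effective divisors $\Delta_{n,a}$, one for each Wahl singularity, defined on the base of a family. Near an unobstructed surface with one Wahl singularity, they give the usual boundary divisor. We prove an analogue of Mumford's relations for curves \cite{M77}, and it shows that each $\Delta_{n,a}$ is numerically a combination of tautological classes (see \cite{A26} for such classes on KSBA spaces). The input is Reid's Riemann--Roch formula for canonical threefolds \cite{R87}. That this formula determines the basket is due to Fletcher \cite{F89}. Our positivity statement is a relative form of Miyaoka's inequality for $K\cdot c_2$ \cite{Mi87}, and it rests on theorems of Moriwaki \cite{Mo98} and Guenancia \cite{G16}. An earlier result in the spirit of Theorem \ref{B}(1) is the quasi-affineness of the moduli space of Enriques surfaces, proved by Borcherds \cite{B96}, and through Riemann--Roch by Pappas \cite{P08}.

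In \S\ref{s2} we collect the tools and define $\Delta_{n,a}$. In \S\ref{s3} we compute its class and prove Theorem \ref{A}. The positivity statement is in \S\ref{s4}, and the proof of Theorem \ref{B} is in \S\ref{s5}. In \S\ref{s6} we locate the singularities of \cite{SU16} among these divisors, and we give some examples.

\subsection*{Notation}

We work over $\C$, and $\chi=1-q+p_g$. Numerical equivalence is denoted by $\equiv$. A \textit{type} is a pair $(n,a)$ of coprime integers with $1\leq a\leq n/2$. For a type $(n,a)$ we put
$$l_{n,a}(m)=\frac{\overline{ma}\,(n-\overline{ma})}{2n},$$
where the bar is the residue modulo $n$ in $\{0,\ldots,n-1\}$. A \textit{general curve} in a smooth projective variety is a general complete intersection of very ample divisors, or the variety itself if it is a curve.

\section{Families and baskets} \label{s2}

\textbf{Families.} A \textit{family} is a flat projective morphism $f\colon \X\to B$ whose fibers $X_b$ are members of $\M$, and such that all the sheaves $\omega_{\X/B}^{[m]}$ are flat and commute with base change \cite{Kol23}. Thus $mK_{X_b}$ is Cartier if and only if $mK_{\X/B}$ is Cartier near $X_b$. We fix a common multiple $N$ of the indices of the members of $\M$.

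A family is \textit{admissible} if $B$ is smooth, connected and projective of positive dimension, and the general fiber has only Du Val singularities. The KSBA moduli stack is a proper Deligne--Mumford stack, so it has a finite cover by a scheme. Hence for $T$ as in Theorem \ref{A} with $\dim T\geq 1$, there is an admissible family whose moduli map $\rho\colon B\to T$ is surjective and generically finite.

\begin{lemma} \label{canonical}
Let $f\colon\X\to B$ be admissible. Then $\X$ has canonical singularities. Let $\tau\colon\Y\to\X$ be a projective crepant birational morphism with $\Y$ terminal. Then $g=f\circ\tau$ is smooth outside a closed subset of $\Y$ of codimension at least $2$.
\end{lemma}

\begin{proof}
The variety $\X$ is Cohen--Macaulay and smooth in codimension one, so it is normal. Let $\Gamma$ be a prime divisor over $\X$, with discrepancy $a(\Gamma)$. If $\Gamma$ dominates $B$, then $a(\Gamma)\geq 0$ because the generic fiber is Du Val. Otherwise, let $t_1,\ldots,t_r$ be local coordinates which define the image of $\Gamma$ in $B$ near a general point. By inversion of adjunction, the pair $(\X,f^*\{t_1\cdots t_r=0\})$ is log canonical; see \cite[Ch.~4]{Kol23}. So
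$$a(\Gamma)\geq -1+\sum_{i=1}^r \ord_\Gamma(t_i)\geq r-1\geq 0.$$
This proves the first claim.

Now let $\Gamma$ be a prime divisor on $\Y$, so that $a(\Gamma)=0$. If $\Gamma$ dominates $B$, then $g$ is smooth at its general point, since the generic fiber of $g$ is a terminal surface. If not, the inequality gives $r=1$ and $\ord_\Gamma(t_1)=1$. Since $\Gamma\to g(\Gamma)$ is generically smooth, $g$ is again smooth at the general point of $\Gamma$.
\end{proof}

Such a $\tau$ exists by \cite[Cor.~1.4.3]{BCHM10}, and it is an isomorphism over the smooth locus of $\X$. We fix one for each admissible family, and we write $L=K_{\Y/B}=\tau^*K_{\X/B}$.
\bigskip

\textbf{Tautological classes.} For a family over a smooth projective base, let
$$\kappa=f_*(K_{\X/B}^3),\qquad \lambda_m=c_1\big(\det Rf_*\omega_{\X/B}^{[m]}\big)\quad (m\geq 0).$$
These classes commute with base change, and $\lambda_1=-\lambda_0$ by duality. They have degree zero on the curves contracted by the moduli map, because over such a curve the family becomes trivial after a finite cover. We use three known facts.
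\begin{itemize}
\item The divisor $K_{\X/B}$ is nef \cite{Fu18}.
\item The class $\kappa$ is the pullback of an ample $\Q$-line bundle on $\M$ \cite{PX17}.
\item The sheaves $R^if_*\O_\X$ are locally free and commute with base change \cite{KK10,Kol23}.
\end{itemize}
If $p_g=0$, then $q=0$, and the last fact gives $\lambda_0=\lambda_1=0$.
\bigskip

\textbf{Baskets.} The following is in \cite[\S6 and \S10]{R87}. A terminal threefold singularity is a cyclic quotient of an isolated hypersurface singularity, so its versal $\Q$-Gorenstein deformation has a smooth base. The singularities of the general fiber are quotient points $\frac1n(1,-1,a)$. The list of their types $(n,a)$ is the \textit{basket}. The index of the singularity is the least common multiple of the $n$ in its basket. By openness of versality, the union of the baskets of the singular points is constant in a $\Q$-Gorenstein deformation.

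Let $V$ be a projective canonical threefold, and let $V'\to V$ be a projective crepant birational morphism with $V'$ terminal. For $m\geq1$ we have
\begin{equation} \label{reid1}
\chi(V,mK_V)=\frac{m(m-1)(2m-1)}{12}K_V^3-(2m-1)\chi(\O_V)+\sum\sum_{j=1}^{m-1}l_{n,a}(j),
\end{equation}
\begin{equation} \label{reid2}
K_{V'}\cdot c_2(V')=-24\chi(\O_V)+\sum\Big(n-\frac1n\Big).
\end{equation}
The unlabelled sums run over the baskets of all the points of $V'$.
\bigskip

\textbf{Wahl divisors.} Let $f$ be admissible. Since $\Y$ is terminal, its singular locus has codimension at least $3$. Let $W$ be a component of codimension $3$. A \textit{slice} at a smooth point $y$ of $W$ is an analytic germ $\{\phi=0\}\subset(\Y,y)$, where $\phi$ is a tuple of functions which restrict to local coordinates on $W$ centered at $y$.

\begin{lemma} \label{slice}
There is a dense open set $W^\circ\subset W$ such that all slices at points of $W^\circ$ are terminal threefold singularities with the same basket.
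\end{lemma}

\begin{proof}
Take a log resolution $\nu\colon\mathcal Z\to\Y$ which is an isomorphism over the smooth locus. Choose $W^\circ$ smooth, disjoint from the other components of the singular locus, and such that all strata of the exceptional divisor are smooth over $W^\circ$. Let $V=\{\phi=0\}$ be a slice at $y\in W^\circ$. Then $\phi\circ\nu$ is a submersion on each stratum along $\nu^{-1}(y)$. So $\nu^{-1}(V)$ is smooth and transversal to the strata. Hence $V$ is Cohen--Macaulay with an isolated singularity, and $\nu^{-1}(V)\to V$ is a log resolution. By adjunction its discrepancies are discrepancies of $\nu$. Thus $V$ is terminal.

Let $\phi$ and $\phi'$ define two slices at $y$. After a linear change we may assume $d\phi=d\phi'$ on $T_yW$. Then $(1-s)\phi+s\phi'$ defines a slice for all $s$. Moreover the level sets of $\phi$ are slices at the points of $W^\circ$ near $y$. Both are $\Q$-Gorenstein deformations in which each fiber has a single singular point, so the basket is constant in both. Since $W^\circ$ is connected, the lemma follows.
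\end{proof}

Let $w_{n,a}(W)$ be the number of times that $(n,a)$ occurs in this basket. We define the \textit{Wahl divisor} of type $(n,a)$, and a weighted sum of these divisors, by
$$\Delta_{n,a}=\sum_W w_{n,a}(W)\,g_*[W],\qquad \Delta=\sum_{(n,a)}\Big(n-\frac1n\Big)\Delta_{n,a}.$$
They are effective divisors on $B$, the second with rational coefficients.

Let $C\subset B$ be a general curve. By Bertini's theorem, $\Y_C=g^{-1}(C)$ is terminal, and it is crepant and birational over $\X_C=f^{-1}(C)$. Its singular points lie on the sets $W^\circ$. There are $g_*[W]\cdot C$ of them on $W^\circ$, and at each one $\Y_C$ is a slice. Therefore:
\begin{equation} \label{count}
\text{the type $(n,a)$ occurs $\Delta_{n,a}\cdot C$ times in the baskets of $\Y_C$.}
\end{equation}

\begin{lemma} \label{index}
If $b\in\Supp\Delta_{n,a}$, then $n$ divides the index of $X_b$. If $E\subset B$ is a prime divisor, then the index of the general fiber over $E$ is the least common multiple of the $n$ such that $E\subset\Supp\Delta_{n,a}$ for some $a$.
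\end{lemma}

\begin{proof}
Suppose $mK_{X_b}$ is Cartier. Then $mK_\Y$ is Cartier over a neighborhood of $b$. So it is Cartier on the general slice of each $W$ with $b\in g(W)$. This gives the first claim.

For the second, let $m$ be the least common multiple in the statement. Let $C$ be a general curve, and let $b\in C\cap E$. Then $mK_{\Y_C}$ is Cartier near the fiber over $b$, and it is numerically trivial over $\X_C$. By the relative base point free theorem \cite[Thm.~3.24]{KM98}, all its large multiples are pullbacks of Cartier divisors near $X_b$. Taking two consecutive multiples, we see that $mK_{\X_C}$ is Cartier near $X_b$. So the index of $X_b$ divides $m$, and the first claim gives equality.
\end{proof}

In particular $\Delta_{n,a}=0$ unless $n$ divides $N$.

\section{The index} \label{s3}

\subsection{The classes of the Wahl divisors}

\begin{theorem} \label{mumford}
For every admissible family and every $m\geq1$,
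\begin{equation} \label{relation}
\lambda_m\equiv\frac{m(m-1)(2m-1)}{12}\,\kappa+(2m-1)\lambda_1+\sum_{(n,a)}\sum_{j=1}^{m-1}l_{n,a}(j)\,\Delta_{n,a}.
\end{equation}
Each $\Delta_{n,a}$ is numerically equivalent to a linear combination of $\kappa,\lambda_1,\ldots,\lambda_N$, with rational coefficients which depend only on $n$, $a$ and $N$.
\end{theorem}

\begin{proof}
By the Hodge index theorem, a divisor of degree zero on all general curves is numerically trivial. So let $C$ be a general curve, of genus $h$, and let $V=\X_C$. We have $K_V=K_{V/C}+f^*K_C$. Hence $K_V^3=\kappa\cdot C+6(h-1)K^2$. For $m\geq 0$, Riemann--Roch on $C$ gives
$$\chi(V,mK_V)=\lambda_m\cdot C+(2m-1)(h-1)\Big(\chi+\frac{m(m-1)}{2}K^2\Big).$$
In particular
\begin{equation} \label{chiO}
\chi(\O_V)=-\lambda_1\cdot C-(h-1)\chi.
\end{equation}
We substitute these in \eqref{reid1}, with $V'=\Y_C$. The terms with $h-1$ cancel. By \eqref{count}, what remains is the degree of \eqref{relation} on $C$.

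Subtracting two consecutive relations, we get
\begin{equation} \label{difference}
\sum_{(n,a)}l_{n,a}(m)\,\Delta_{n,a}\equiv\lambda_{m+1}-\lambda_m-2\lambda_1-\frac{m^2}{2}\kappa.
\end{equation}
We claim that the functions $l_{n,a}$ on the positive integers are linearly independent (cf.\ \cite{F89}). The Fourier series of $x(1-x)$ on $[0,1]$ gives
$$l_{n,a}(m)=\frac{n}{2\pi^2}\sum_{k\geq1}\frac{1-\cos(2\pi kma/n)}{k^2}.$$
With $\mu$ the M\"obius function, it follows that
$$\sum_{k\geq1}\frac{\mu(k)}{k^2}\,l_{n,a}(km)=\frac{n}{2\pi^2}\big(1-\cos(2\pi ma/n)\big).$$
So a linear relation among the $l_{n,a}$ gives one among the functions $1-\cos(2\pi ma/n)$. These are independent, by independence of characters, because the numbers $a/n\in(0,1/2]$ are distinct. This proves the claim.

When $n$ divides $N$, the function $l_{n,a}$ has rational values, has period $N$, and vanishes at $N$. Hence the system \eqref{difference} with $1\leq m\leq N-1$ can be solved for the $\Delta_{n,a}$ over $\Q$.
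\end{proof}

The sum of $l_{n,a}$ over $n$ consecutive integers is $(n^2-1)/12$. Thus, when $N$ divides $m$, relation \eqref{relation} reads
\begin{equation} \label{divisible}
\lambda_m\equiv\frac{m(m-1)(2m-1)}{12}\,\kappa+(2m-1)\lambda_1+\frac{m}{12}\,\Delta.
\end{equation}

\subsection{Purity}

The point is that a Wahl divisor cannot be contracted by the moduli map, even locally over $T$.

\begin{proposition} \label{pure}
Consider an admissible family whose moduli map $\rho\colon B\to T$ is surjective and generically finite. Then $\rho(\Supp\Delta_{n,a})$ is empty or of pure codimension one in $T$.
\end{proposition}

\begin{proof}
Let $B\stackrel{\pi}{\to}B_0\to T$ be the Stein factorization. So $B_0$ is normal, $\pi$ is birational, and $B_0\to T$ is finite. By Theorem \ref{mumford}, $\Delta_{n,a}$ has degree zero on all curves contracted by $\pi$. Let $U\subset B_0$ be the complement of the components of $\pi(\Supp\Delta_{n,a})$ of codimension one. Over $U$, the effective divisor $\Delta_{n,a}$ is $\pi$-exceptional and $\pi$-numerically trivial. By the negativity lemma \cite[Lemma 3.39]{KM98}, it is zero over $U$. Hence all components of $\pi(\Supp\Delta_{n,a})$ are divisors, and so are their images in $T$.
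\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume $\dim T\geq1$. Let $[X]\in T$, and take $\rho\colon B\to T$ as in Proposition \ref{pure}. After blowing up a point of $B$ and pulling back the family, we may assume that a prime divisor $E\subset B$ is mapped to the point $[X]$. By Lemma \ref{index}, the index of $X$ is the least common multiple of the $n$ with $E\subset\Supp\Delta_{n,a}$.

For each such $(n,a)$, Proposition \ref{pure} gives a prime divisor of $T$ through $[X]$ contained in $\rho(\Supp\Delta_{n,a})$. By Lemma \ref{index}, $n$ divides the index of all its members. If $mK_X$ is not Cartier, then one of these $n$ does not divide $m$. So $mK$ is not Cartier on any member of the corresponding divisor. This proves the first statement. The second follows as well, since the index of any surface near $X$ divides the index of $X$.
\end{proof}

\section{Positivity} \label{s4}

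Let $B$ be smooth and projective. A $\Q$-divisor $D$ on $B$ is \textit{weakly positive at} $b$ if, for every ample $\Q$-divisor $A$, the divisor $D+A$ is $\Q$-linearly equivalent to an effective $\Q$-divisor which misses $b$. This depends only on the numerical class of $D$, and it is preserved by limits. It implies $D\cdot\Gamma\geq0$ for every irreducible curve $\Gamma$ through $b$. We use the following two results.

\begin{theorem}[Moriwaki \cite{Mo98}] \label{moriwaki}
Let $p\colon S\to B$ be a surjective morphism of smooth projective varieties with $\dim S=\dim B+1$, and let $\E$ be a vector bundle of rank $2$ on $S$. Assume that $p$ is smooth over $b$, and that $\E$ is semistable on the curve $p^{-1}(b)$. Then $p_*\big(4c_2(\E)-c_1(\E)^2\big)$ is weakly positive at $b$.
\end{theorem}

\begin{lemma} \label{semistable}
Let $X$ be a normal KSBA surface, and let $k$ be large and divisible. A general member of $|kK_X|$ is a smooth connected curve in the smooth locus of $X$, and $\Omega_X^1$ is semistable on it.
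\end{lemma}

\begin{proof}
The tangent sheaf of a log canonical variety with $K_X$ ample is semistable with respect to $K_X$ \cite[Thm.~A]{G16}. Now apply Flenner's restriction theorem for normal projective varieties \cite{Fl84}.
\end{proof}

\begin{theorem} \label{positive}
For an admissible family, the divisor $96\lambda_1+4\Delta-\kappa$ is weakly positive at every $b\in B$ such that $X_b$ is normal.
\end{theorem}

\begin{proof}
Let $U$ be the smooth locus of $\Y$. On $U$ we have the exact sequence
\begin{equation} \label{cotangent}
0\to g^*\Omega_B^1\to\Omega_U^1\to\Omega_{U/B}^1\to0,
\end{equation}
and $c_1(\Omega^1_{U/B})=L$. The complement of $U$ has codimension at least $3$. So $c_2(\Omega^1_{U/B})$ extends uniquely to a cycle class $c_2$ of codimension $2$ on $\Y$. Let $\gamma=g_*(L\cdot c_2)$. Let $e=12\chi-K^2$ be the Euler number of the general fiber of $g$.

We first compute $\gamma$. Let $C$ be a general curve of genus $h$, and let $V=\Y_C$. Then
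\begin{align*}
\gamma\cdot C&=(K_V-g^*K_C)\cdot\big(c_2(V)-K_V\cdot g^*K_C\big)\\
&=K_V\cdot c_2(V)-(2h-2)(e+K^2)\\
&=K_V\cdot c_2(V)-24(h-1)\chi.
\end{align*}
By \eqref{reid2}, \eqref{count} and \eqref{chiO}, this is $(24\lambda_1+\Delta)\cdot C$. Hence $\gamma\equiv24\lambda_1+\Delta$, and we have to show that $4\gamma-\kappa$ is weakly positive at $b$.

We now cut the family down to a family of curves. Let $A$ be ample on $B$, and let $\epsilon>0$ be rational. Since $K_{\X/B}$ is nef and $f$-ample, $H=K_{\X/B}+\epsilon f^*A$ is ample. Take $k$ large and divisible, let $D\in|kH|$ be general, and put $S=\tau^{-1}(D)$. By Bertini's theorem, $S$ is irreducible, $S\cap U$ is smooth, and $S\setminus U$ has codimension at least $3$ in $S$. By Serre vanishing, $D_b=D\cap X_b$ is a general member of $|kK_{X_b}|$, so Lemma \ref{semistable} applies to it. Near $D_b$, the morphism $f$ is smooth, $\tau$ is an isomorphism, and $S\to B$ is smooth.

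Let $\G$ be the restriction of $\Omega^1_{U/B}$ to $S\cap U$. The restriction of \eqref{cotangent} is a locally free resolution of $\G$ of length one. By Lemma \ref{canonical}, $\G$ is locally free in codimension one. Hence it is torsion free. Its double dual $\E$ satisfies
$$c_1(\G)=c_1(\E),\qquad c_2(\G)=c_2(\E)+Q,$$
where $Q$ is the effective cycle of codimension $2$ defined by $\E/\G$. The closure $\overline Q\subset S$ does not meet $D_b$, because $\G$ is locally free there.

The reflexive sheaf $\E$ is locally free on an open set $S^\circ\subset S\cap U$ which contains $D_b$, and whose complement in $S$ has codimension at least $3$. Choose a projective resolution $S'\to S$, isomorphic over $S^\circ$, on which $\E|_{S^\circ}$ extends to a vector bundle $\E'$. Let $p\colon S'\to B$ be the induced morphism. A cycle class of codimension $2$ on $S$ is determined by its restriction to $S^\circ$. Therefore
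\begin{align*}
p_*\big(4c_2(\E')-c_1(\E')^2\big)+4g_*\overline Q&=g_*\big(k\,\tau^*H\cdot(4c_2-L^2)\big)\\
&=k\big(4\gamma-\kappa+\epsilon(4e-K^2)A\big).
\end{align*}
On the left, the first term is weakly positive at $b$ by Theorem \ref{moriwaki}. The second is effective and misses $b$. We divide by $k$ and let $\epsilon$ tend to $0$.
\end{proof}

\section{$p_g=0$} \label{s5}

In this section $p_g=0$. We fix $T$ as in Theorem \ref{B}, and an admissible family with $\rho\colon B\to T$ surjective and generically finite. Now $\lambda_1=0$. So $4\Delta-\kappa$ is weakly positive at all points with normal fiber. By Lemma \ref{index}, we have $\rho(\Supp\Delta)\subset Z$.

\subsection{Existence} \label{existence}

Let $\Gamma\subset T$ be an irreducible complete curve with a normal member. Choose an irreducible curve $\Gamma'\subset B$ which maps onto $\Gamma$. It contains a point with normal fiber, so
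\begin{equation} \label{meets}
\Delta\cdot\Gamma'\geq\tfrac14\,\kappa\cdot\Gamma'>0.
\end{equation}
Hence $\Gamma$ meets $Z$. In particular $Z$ is nonempty, and it is a divisor by Theorem \ref{A}. This proves Theorem \ref{B}(1).

\subsection{Connectedness}

Assume $\dim T\geq2$. Let $Z_1$ and $Z_2$ be irreducible components of $Z$ which have a normal member. Since normality is open, their general members are normal. Let $E_i$ be a component of $\rho^{-1}(Z_i)$ which dominates $Z_i$. By Theorem \ref{A}, $Z_i$ is a divisor. So $E_i$ is a divisor, and $\rho$ is quasi-finite at a general point $b_i\in E_i$.

In the Stein factorization of $\rho$, the morphism $\pi\colon B\to B_0$ is then an isomorphism near $b_1$ and $b_2$. Moreover $\kappa$ is the pullback of an ample class on $B_0$. Hence $\kappa\sim_\Q 2A+G$, where $A$ is an ample $\Q$-divisor, and $G$ is effective and misses $b_1$ and $b_2$. We write
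$$4\Delta\sim_\Q(4\Delta-\kappa+A)+A+G.$$
By Theorem \ref{positive}, for $k$ large and divisible the linear system $|k\Delta|$ defines a birational map, and $b_1$ and $b_2$ are not base points.

Let $F$ be the fixed part of $|k\Delta|$, and let $R=k\Delta-F$. Then $R$ is effective, and
$$E_1\cup E_2\subset\Supp R\subset\Supp\Delta.$$
The system $|R|$ is birational and has no fixed components. Let $\Sigma\subset B$ be a general complete intersection surface of very ample divisors, with $\Sigma=B$ if $\dim B=2$. Then $R|_\Sigma$ is nef with positive self-intersection. By the Hodge index theorem, its support is connected. It meets both $E_1$ and $E_2$. Applying $\rho$, we see that $Z_1$ and $Z_2$ are in the same connected component of $Z$. This proves Theorem \ref{B}(2).

\subsection{Further degenerations}

The singularities of a log terminal member $X$ of $\M$ are Du Val, or of the form $\frac{1}{dn^2}(1,dna-1)$ with $n\geq2$ and $\gcd(n,a)=1$ \cite[\S3]{KSB88}. Let $w(X)$ be the sum of the numbers $d$ over the non-Gorenstein points. Then $X$ has a crepant partial resolution with $w(X)$ Wahl singularities \cite{BC94}. The versal $\Q$-Gorenstein deformation of a non-Gorenstein point of $X$ is
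\begin{equation} \label{versal}
\{xy=z^{dn}+t_{d-1}z^{(d-1)n}+\cdots+t_1z^n+t_0\}\subset\tfrac1n(1,-1,a).
\end{equation}
The contribution of a fiber of \eqref{versal} to $w$ is the least $j$ with $t_j\neq0$, where $t_d=1$. In particular $w$ is upper semicontinuous.

\begin{proposition} \label{jump}
Let $\Gamma\subset T$ be an irreducible complete curve whose members are all log terminal. Then $w$ is not constant on $\Gamma$.
\end{proposition}

\begin{proof}
Suppose that $w$ is constant. Let $C\to B$ be a morphism from a smooth projective curve which covers $\Gamma$. By \eqref{meets} we have $\Delta\cdot C>0$. We will show that $\Delta\cdot C\leq0$.

At each non-Gorenstein point of a fiber, all the $t_j$ in \eqref{versal} vanish identically along $C$. So the family over $C$ is locally trivial at these points. We now replace $C$ by a finite cover. We may then assume that these points form disjoint sections $\sigma_i$, with constant cyclic local groups $G_i$ of orders $r_i$. We may also resolve the Du Val singularities simultaneously \cite{Ar74}. The result is a compact complex orbifold $V$, with an orbifold submersion to $C$. This does not change the degrees of $\kappa$ and $\lambda_m$. Let $\delta=K_{V/C}\cdot c_2(\Omega^1_{V/C})$ in the orbifold sense. Let $\psi_i=K_{V/C}\cdot\sigma_i$, which is nonnegative since $K_{V/C}$ is nef.

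We apply the orbifold Riemann--Roch theorem \cite{Ka79} to $mK_{V/C}$, where $m\geq0$ is a multiple of $N$. The groups $G_i$ act trivially on this line bundle. We obtain
\begin{equation} \label{kawasaki}
\lambda_m\cdot C=\frac{m(m-1)(2m-1)}{12}\,\kappa\cdot C+\frac{2m-1}{24}\,\delta+\sum_i\int_{\sigma_i}e^{m(x+y)}\Phi_i(x,y),
\end{equation}
where
$$\Phi_i(x,y)=\frac1{r_i}\sum_{(\xi,\eta)}\frac{1}{(1-\xi e^x)(1-\eta e^y)}.$$
Here $x,y$ are the Chern roots of the orbifold conormal bundle of $\sigma_i$, so that $x+y$ has degree $\psi_i$. The pairs $(\xi,\eta)$ are the eigenvalues on this bundle of the nontrivial elements of $G_i$.

Each of $\xi$ and $\eta$ runs once through the nontrivial $r_i$-th roots of unity, and $\sum|1-\xi|^{-2}=(r_i^2-1)/12$. So the Cauchy--Schwarz inequality bounds the real number $\Phi_i(0,0)$:
$$\Phi_i(0,0)\leq\frac1{12}\Big(r_i-\frac1{r_i}\Big).$$
For the linear term, we use $\xi/(1-\xi)^2=-|1-\xi|^{-2}$, and we pair each element of $G_i$ with its inverse. Since $(1-\eta)^{-1}+(1-\bar\eta)^{-1}=1$, the coefficient of $x$ in $\Phi_i$ is
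$$\frac1{r_i}\sum_{(\xi,\eta)}\frac{\xi}{(1-\xi)^2(1-\eta)}=-\frac1{24}\Big(r_i-\frac1{r_i}\Big).$$
The coefficient of $y$ is the same.

Put $\theta=\sum_i(r_i-1/r_i)\psi_i$. Since $\lambda_0=0$, the case $m=0$ of \eqref{kawasaki} gives $\delta=-\theta$. Comparing the terms linear in $m$ in \eqref{divisible} and \eqref{kawasaki}, we find
$$\Delta\cdot C=\delta+12\sum_i\Phi_i(0,0)\,\psi_i\leq-\theta+\theta=0.$$
This is a contradiction.
\end{proof}

\begin{proposition} \label{corner}
Let $T'\subset T$ be an irreducible closed subvariety whose members are all log terminal, and let $w_0$ be the general value of $w$ on $T'$. Then $T'$ has a member $X$ with $w(X)\geq w_0+\dim T'$.
\end{proposition}

\begin{proof}
By induction, it is enough to find a divisor of $T'$ on which $w>w_0$, when $\dim T'\geq1$. Take a normal finite cover of $T'$ which carries a family. By Proposition \ref{jump}, it has a point $s$ with $w(X_s)>w_0$. The germ of the cover at $s$ is irreducible, and each non-Gorenstein point of $X_s$ defines functions $t_0,\ldots,t_{d-1}$ on it, which vanish at $s$. For one of these points, the functions are not all identically zero. Let $t_j$ be the first nonzero one. Then $\{t_j=0\}$ has codimension one, and $w>w_0$ on it.
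\end{proof}

Theorem \ref{B}(3) is the case $T'=T$.

\section{Overview of some boundary divisors} \label{s6}

The table below concerns the log canonical singularities with a rational homology disk smoothing, in the notation of \cite{SU16}. It shows the basket of the standard smoothing, and its contribution to the degree of $\Delta$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
{\bf Singularity} & {\bf Basket} & {\bf Contribution to $\Delta$}\\
\hline
$\frac1{n^2}(1,na-1)$ & $(n,a)$ & $n-\frac1n$\\
$[3,3,3;4]$ & $(3,1),(3,1),(3,1)$ & $8$\\
$[4,2,4;3]$ & $(4,1),(2,1),(4,1)$ & $9$\\
$[2,3,6;2]$ & $(2,1),(3,1),(6,1)$ & $10$\\
\hline
\end{tabular}
\end{center}
\smallskip

For the first row, the total space of \eqref{versal} with $d=1$ is $\frac1n(1,-1,a)$. For the other rows, the total space is a cyclic quotient of the anticanonical cone over a del Pezzo surface of degree $9$, $8$ or $6$ (see \cite{W81,LW86}). The blow-up of the vertex is crepant. On it, the points with nontrivial stabilizer lie on the elliptic double curve of the central fiber. They give one point $\frac1n(1,-1,1)$ for each leg $-n$ of the singularity.

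Four remarks conclude the paper.

\textbf{(1)} Relation \eqref{relation} can be checked on the Campedelli surfaces which are $(\Z/2\Z)^3$-covers of $\P^2$ branched along seven lines \cite{AP09}. Fix six lines, and move the seventh in a general divisor of bidegree $(1,2)$ in $\P^2\times\P^1$. Then $2K_{\X/\P^1}$ is the pullback of $\O(1,2)$, so $\kappa$ and $\lambda_2$ both have degree $6$. There are six non-Gorenstein fibers, each with two points $\frac14(1,1)$. So $\Delta_{2,1}$ has degree $12$, in agreement with $\lambda_2\equiv\frac12\kappa+\frac14\Delta_{2,1}$.

\textbf{(2)} Purity of the index fails for local families of threefolds. Let $q_1$ and $q_2$ be general quadratic forms in five variables, and consider
$$\{q_1=t_1,\ q_2=t_2\}\subset\tfrac12(1,1,1,1,1).$$
The fiber over the origin of the $(t_1,t_2)$-plane is log terminal of index $2$. All the other fibers are Gorenstein.

\textbf{(3)} The hypothesis $p_g=0$ in Theorem \ref{B} cannot be dropped. The product of a Kodaira fibration with a fixed curve of genus at least $2$ is a smooth complete family with $\deg\kappa=72\deg\lambda_1>0$. This also shows that the constant $96$ in Theorem \ref{positive} cannot be replaced by a number smaller than $72$. We do not know the best constant.

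\textbf{(4)} Consider a two-dimensional component with $p_g=0$ and $K^2=4$, as in the last remark of \cite{SU16}. By Theorem \ref{B}(2), any two of its boundary curves given by Wahl or elliptic quotient singularities are joined by a chain of non-Gorenstein boundary curves. By Proposition \ref{jump}, each curve given by a Wahl singularity contains a surface which is not log terminal or has $w\geq2$. We do not know whether all the simply connected examples with $K^2=4$ lie on one component.

\end{document}
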